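\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\bb}{\mathbf{B}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\ch}{\mathcal{H}}
\newcommand{\cs}{\mathcal{S}}
\newcommand{\cd}{\mathcal{D}}
\newcommand{\crr}{\mathcal{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pv}{p\text{-var}}
\newcommand{\qv}{q\text{-var}}
\DeclareMathOperator{\capa}{Cap}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Polar sets of fractional RDEs]{On polar sets of solutions to differential systems driven by a fractional Brownian motion}
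\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This article characterizes the sets hit by the solution of a differential equation driven by a fractional Brownian motion with Hurst parameter $H>1/4$. Under H\"ormander's condition, and for a drift of order at most $1/H$, we bound hitting probabilities above and below by one and the same capacity. For elliptic systems in $\R^n$ this is the Newtonian capacity of index $n-1/H$, a result which appears to be new even for fractional Brownian motion itself. We also show that the restriction on the order of the drift cannot be relaxed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $B$ be a $d$-dimensional fractional Brownian motion (fBm) with Hurst parameter $H\in(1/4,1)$, and let $X$ solve the rough differential equation
\begin{equation}\label{eq:sde}
X_t=x_0+\int_0^tV_0(X_s)\,ds+\sum_{i=1}^d\int_0^tV_i(X_s)\,dB^i_s,\qquad t\ge0,
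\end{equation}
in $\R^n$. By Kakutani's theorem, a Brownian motion hits a set with positive probability exactly when that set has positive capacity. We look for the corresponding statement for $X$, which in general is neither Markovian nor Gaussian.

The capacity of a Borel set $A$ with respect to a kernel is the reciprocal of the least energy of a probability measure with compact support in $A$. We write $\capa_\beta$ when the kernel is ${\rm K}_\beta(|x-y|)$, where ${\rm K}_\beta(r)$ equals $r^{-\beta}$, $\log(N_0/r)$ or $1$ according as $\beta>0$, $\beta=0$ or $\beta<0$, and $N_0$ is a large constant. The earlier results closest to ours are the following.
\begin{itemize}
\item For fBm, hitting probabilities are bounded below by a capacity and above by a Hausdorff measure \cite{Xi}. Points are polar in the critical dimension \cite{Ta,DMX}. The recent paper \cite{HLX} extends the latter result, and describes the characterization of polar sets as unresolved for Gaussian fields other than the Brownian sheet \cite{KS}.
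\item For elliptic systems, Baudoin, Nualart, Ouyang and Tindel \cite{BNOT} ask whether a single capacity decides which sets are hit. For $A$ in a fixed compact set and any $\eta>0$ they obtain
\begin{equation}\label{eq:bnot}
c\,\capa_{n-1/H}(A)\le\PP\big(X([a,b])\cap A\ne\varnothing\big)\le C_\eta\capa_{n-1/H-\eta}(A).
\end{equation}
\item Geng and Wang \cite{GW} treat equiregular H\"ormander systems without drift. They use the control distance, and replace $n$ by the homogeneous dimension $Q$. Their indices are $Q-1/H-\eta_1$ in the upper bound and $Q-1/H+\eta_2$ in the lower bound, where $\eta_2$ may be taken to be $0$ if $Q=n$.
\end{itemize}
For $H=1/2$ one can appeal to Markovian potential theory; see \cite{CL} for hypoelliptic diffusions. Let us also mention \cite{DNP}, where a similar loss $\eta$ is removed from a Hausdorff measure bound for stochastic heat equations.

We remove both losses, as well as the equiregularity assumption. For a word $\alpha$ of length $|\alpha|$ in the letters $1,\dots,d$, define $V_{[\alpha]}$ by $V_{[i]}=V_i$ and $V_{[i\alpha]}=[V_i,V_{[\alpha]}]$.

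\begin{hypothesis}\label{hyp:hor}
The vector fields $V_0,\dots,V_d$ belong to $C_b^\infty(\R^n)$, and the brackets $V_{[\alpha]}$ span $\R^n$ at every point.
\end{hypothesis}

\begin{hypothesis}\label{hyp:drift}
There are smooth functions $c_\alpha$ such that $V_0=\sum_{|\alpha|\le1/H}c_\alpha V_{[\alpha]}$.
\end{hypothesis}

Hypothesis \ref{hyp:drift} holds if $V_0=0$. It holds for every $V_0$ if the brackets of length at most $1/H$ span $\R^n$ everywhere, and in particular in the elliptic case.

Let $\rho$ be the control (Carnot--Carath\'eodory) distance of $V_1,\dots,V_d$. Denote by $D(x,r)$ its open balls and by $v(x,r)$ their Lebesgue measure. Our kernel and capacity are
\begin{equation}\label{eq:G}
G(x,y)=1+\int_{\rho(x,y)\wedge1}^1\frac{r^{1/H}}{v(x,r)}\,\frac{dr}{r},\qquad
\capa(A)=\Big[\inf_\mu\mathcal E(\mu)\Big]^{-1},
\end{equation}
where $\mathcal E(\mu)=\iint G\,d\mu\,d\mu$ and $\mu$ ranges over probability measures with compact support in $A$. Our results are as follows.

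\smallskip\noindent\textbf{(1)} The main theorem is a two-sided estimate with a single capacity.

\begin{theorem}\label{thm:main}
Let $H\in(1/4,1)$ and assume Hypotheses \ref{hyp:hor} and \ref{hyp:drift}. Fix $0<a<b<\infty$ and a compact set $K\subset\R^n$. There are constants $c,C>0$ such that, for all Borel sets $A\subset K$,
\begin{equation}\label{eq:main}
c\,\capa(A)\le\PP\big(X([a,b])\cap A\ne\varnothing\big)\le C\,\capa(A).
\end{equation}
In particular, a Borel set is polar (almost surely not visited at positive times) if and only if its capacity is zero.
\end{theorem}

\noindent\textbf{(2)} The capacity can be made explicit. Let $n_j(y)$ be the dimension of the span of $\{V_{[\alpha]}(y):|\alpha|\le j\}$, with $n_0=0$, and set $Q(y)=\sum_jj\,(n_j(y)-n_{j-1}(y))$.

\begin{corollary}\label{cor}
Under the assumptions of Theorem \ref{thm:main}:
\begin{enumerate}
\item[(i)] If $V_1,\dots,V_d$ span $\R^n$ everywhere, then \eqref{eq:main} holds with $\capa_{n-1/H}$. That is, \eqref{eq:bnot} holds with $\eta=0$.
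\item[(ii)] If $Q(y)\equiv Q$, then \eqref{eq:main} holds with the capacity of the kernel ${\rm K}_{Q-1/H}(\rho(x,y))$.
\item[(iii)] A point $y$ is polar if and only if $Q(y)\ge1/H$.
\end{enumerate}
\end{corollary}

The critical case $Q=1/H$ is included. For $X=x_0+B$, statement (i) holds for every $H\in(0,1)$; see Remark \ref{rem:fbm}.

\smallskip\noindent\textbf{(3)} For no value of $H$ can the threshold $1/H$ in Hypothesis \ref{hyp:drift} be raised to a larger integer.

\begin{proposition}\label{prop:ex}
Let $\ell>1/H$ be an integer. Take $n=d=2$, $x_0=0$, $V_1=\partial_1$, $V_2=(\sin x_1)^{\ell-1}\partial_2$ and $V_0=\partial_2$, so that the brackets of length at most $\ell$ span $\R^2$ everywhere. Then some compact set $A$ with $\capa(A)=0$ is not polar.
\end{proposition}

We do not attempt to describe the polar sets for such drifts.

Let us outline the method. For a Markov process, the upper bound in \eqref{eq:main} comes from restarting the process at the hitting time and computing an occupation measure; see for instance \cite{BPP}. Our substitute has three ingredients.
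\begin{itemize}
\item We shift the noise along Cameron--Martin directions supported after the hitting time. This gives the required occupation estimate at each \emph{good} scale, meaning one at which the normalized noise is bounded.
\item Bad scales do occur. However, the normalized sizes of the noise at all scales satisfy a joint Gaussian concentration inequality whose constants do not depend on the number of scales.
\item We sort the scales by their contribution to the equilibrium potential. The probability that the bad scales carry a fixed share of that potential is then bounded by an energy, hence by the capacity.
\end{itemize}
Several tools are borrowed. Finite-dimensional shifts are used for densities in \cite{Bis,BL}. We work in the charts of Nagel, Stein and Wainger \cite{NSW}, and obtain non-degeneracy from the H\"older roughness argument of \cite{HP,CHLT}. Borell's inequality is combined with rough path translations as in \cite{CLL}. A division into good and bad scales also underlies Talagrand's covering argument \cite{Ta}. The lower bound follows the second moment scheme of \cite{DKN,BNOT}.

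Section \ref{sec:prelim} collects the background material. Section \ref{sec:dens} contains the density estimates and Section \ref{sec:conc} the concentration estimates. The results above are proved in Section \ref{sec:hit}.

\smallskip\noindent\textbf{Notations:} $U_\delta$ is the open Euclidean ball of radius $\delta$ centered at $0$, and $e_1,\dots,e_d$ is the canonical basis of $\R^d$. We set $r_k=2^{-kH}$. Constants $c,C>0$ may depend on $H$, the vector fields, $x_0$, $a$, $b$ and $K$, but never on $A$. We write $\asymp$ for a two-sided bound with such constants. Since $|x-y|\le C\rho(x,y)$, the points at bounded control distance from $K$ lie in a compact set, and we enlarge $K$ accordingly without comment.

\section{Preliminary material}\label{sec:prelim}

\subsection{Wiener space and rough path above $B$}
We realize $B$ as the canonical two-sided fBm on $\Omega=\{\omega\in C(\R;\R^d):\omega(0)=0\}$. For $H'\in(0,1)$ put
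\[
\|h\|_{H'}^2=c_H\int_\R|\lambda|^{2H'-1}\,|\widehat{\dot h}(\lambda)|^2\,d\lambda ,
\]
with $c_H$ chosen so that $\|\cdot\|_H$ is the norm of the Cameron--Martin space $\ch$. Let $W(h)$ be the Wiener integral of $h\in\ch$. For $\Gamma\ge0$ the Cameron--Martin formula reads
\begin{equation}\label{eq:CM}
\EE[\Gamma]=\EE\big[\Gamma(\omega+h)\,e^{-W(h)-\|h\|_H^2/2}\big].
\end{equation}
For an interval $I\subset[0,\infty)$, let $\cs_I\subset\ch$ consist of the smooth $h$ with $h(0)=0$ whose derivative has compact support in the interior of $I$. Such a shift does not change $X$ before $I$, nor the increments of $B$ after $I$.

Since $H>1/4$, we can fix $q$ with $\max(H,1-H)<1/q<\min(1,H+1/2)$. We then fix $\gamma=1/p\in(1/4,H)$ with $p\notin\mathbb N$, so close to $H$ that $\gamma+1/q>1$ and $2\gamma>H$. For $H'$ near $H$ and every interval $I$,
\begin{equation}\label{eq:emb}
\|h\|_{\qv;I}\le C|I|^{H'}\|h\|_{H'}.
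\end{equation}
Indeed, by scaling we may take $I=[0,1]$. The frequencies $|\lambda|\le1$ contribute a Lipschitz function. The others contribute an element of $W^{1/q,2}$, a space which embeds into the paths of finite $q$-variation \cite{FV06}.

We use the following facts from \cite[Chapters 9 and 15]{FV}. The process $B$ has a canonical lift $\bb$ to a geometric $p$-rough path, and $\sup_{I\subset[0,1]}|I|^{-\gamma}\|\bb\|_{\pv;I}$ has Gaussian tails (rough path norms are homogeneous). Every $p$-variation neighborhood of the lift of a smooth path has positive probability. On an $\ch$-invariant set of full measure, to which we restrict ourselves, $\bb(\omega+h)$ is the translated rough path $T_h\bb(\omega)$ for all $h\in\ch$. Translations satisfy
\begin{equation}\label{eq:transl}
\|T_h\bw\|_{\pv;I}\le C\big(\|\bw\|_{\pv;I}+\|h\|_{\qv;I}\big).
\end{equation}
Each argument below involves only linear combinations of countably many $W(g)$. We may therefore also assume that $W(g)(\omega+h)=W(g)(\omega)+\langle g,h\rangle_\ch$ for all $h\in\ch$.

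Finally, Borell's inequality \cite{Bo} has the following consequence. If $\Xi(\omega+h)\le C(\Xi(\omega)+\|h\|_H)$ for all $\omega$ and $h$, and if $\PP(\Xi\le m)\ge1/2$, then
\begin{equation}\label{eq:borell}
\PP\big(\Xi>C(m+\lambda)\big)\le e^{-\lambda^2/2},\qquad\lambda\ge0.
\end{equation}

\subsection{Control balls}
The distance $\rho$ is finite and induces the Euclidean topology. The next result is due to \cite{NSW}; see \cite[Section 7.1]{SS} for this formulation.

\begin{proposition}\label{prop:nsw}
Given a compact set $K$, there are $l\ge1$ and $r_*\in(0,1]$ with the following properties. For $x\in K$ and $r\le1$,
\[
v(x,r)\asymp\Lambda(x,r):=\sum_{|\alpha_1|,\dots,|\alpha_n|\le l}\big|\det(V_{[\alpha_1]},\dots,V_{[\alpha_n]})(x)\big|\,r^{|\alpha_1|+\dots+|\alpha_n|}.
\]
For $x\in K$ and $r\le r_*$ there is a diffeomorphism $\Phi=\Phi_{x,r}$ of $U_1$ onto an open subset of $D(x,r)$, with $\Phi(0)=x$ and $|\det D\Phi|\asymp v(x,r)$. Uniformly in $x$ and $r$, the fields $Y_i=\Phi^*(rV_i)$, $1\le i\le d$, are bounded in each $C^m(U_1)$, and $\max_{|\alpha|\le l}|\langle e,Y_{[\alpha]}\rangle|\ge c$ on $U_1$ for every unit vector $e$.
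\end{proposition}

Put $\bar Q=nl$. For $x\in K$, $r\le1$ and $\lambda\ge1$ it follows that
\begin{equation}\label{eq:doub}
v(x,r)\ge c\,r^{\bar Q},\qquad v(x,\lambda r)\le C\lambda^{\bar Q}v(x,r).
\end{equation}
Hence $v(x,r)\asymp v(y,r)$ when $\rho(x,y)\le Cr$. For $m\le\infty$ define
\[
\kappa_k(y)=\frac{2^{-k}}{v(y,r_k)},\qquad G_m^\lambda(x,y)=1+\sum_{k=0}^m\kappa_k(y)\1_{\{\rho(x,y)<\lambda r_k\}},\qquad G_m=G_m^1 .
\]
We have $\kappa_{k+1}\asymp\kappa_k$. So for each fixed $\lambda>0$, on $K\times K$ and uniformly in $m$,
\begin{equation}\label{eq:kern}
G_m^\lambda(x,y)\asymp G_m(x,y)\asymp G_m(y,x),\qquad G_\infty\asymp G.
\end{equation}

\subsection{The equation in a chart}
Set $Y_0=\Phi^*(r^{1/H}V_0)$. By Hypothesis \ref{hyp:drift},
\[
Y_0=\sum_{|\alpha|\le1/H}r^{1/H-|\alpha|}(c_\alpha\circ\Phi)\,Y_{[\alpha]}.
\]
The derivatives of $c_\alpha\circ\Phi$ along the brackets of the $Y_i$ are uniformly bounded, and these brackets span uniformly. So $Y_0$ is also bounded in each $C^m$. This is our only use of Hypothesis \ref{hyp:drift}.

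Multiply $Y_0,\dots,Y_d$ by a fixed cutoff function supported in $U_1$ and equal to $1$ on $U_{2/3}$. The resulting systems lie in a compact subset $\mathcal Y$ of $C_b^\infty$, all of whose members satisfy the spanning bound of Proposition \ref{prop:nsw} on $U_{2/3}$. As long as it stays in $U_{1/2}$, the path $y=\Phi^{-1}(X)$ solves
\begin{equation}\label{eq:chart}
dy=Y_0(y)\,d\phi+\sum_{i=1}^dY_i(y)\,dw^i,
\end{equation}
with $\phi(t)=r^{-1/H}t$ and $w=r^{-1}B$. Conversely, a solution of \eqref{eq:chart} which stays in $U_{1/2}$ is mapped by $\Phi$ to a solution of the original equation. We are free to reparametrize time.

Consider \eqref{eq:chart} on an interval $I$ for a general driver $(\phi,\bw)$, and put $\mathsf s(I)=\|\phi\|_{1\text{-var};I}+\|\bw\|_{\pv;I}$. Let $\mathbf J_u$ be the Jacobian of the flow from time $u$ to the right endpoint of $I$. For a vector field $F$ put $Z_u^F=\mathbf J_uF(y_u)$. The following standard facts \cite[Chapters 10--12]{FV} hold uniformly for $Y\in\mathcal Y$, for $\mathsf s(I)\le1$, and for $F$ in a bounded subset of $C_b^\infty$.
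\begin{enumerate}
\item[(R1)] $Z^F$ is bounded, and the increments of $y$ and $Z^F$ over $I'\subset I$ are $O(\mathsf s(I'))$.
\item[(R2)] Let $h_z$ be affine in $z\in\R^n$, with coefficients of bounded $1$-variation. The solution driven by $(\phi,T_{h_z}\bw)$ is smooth in $z$. On bounded sets of $z$, its $C^2$ norm is bounded in terms of those variations. It depends continuously on $(Y,\phi,\bw)$, uniformly in time and locally uniformly in $z$. The derivative of its terminal value in a direction $h$, at $h=0$, is $\sum_i\int_IZ_u^{Y_i}\,dh^i_u$.
\item[(R3)] If $u,u'$ are the endpoints of $I'\subset I$, then
\[
\Big|Z^F_{u'}-Z^F_u-\sum_{i=1}^dZ_u^{[Y_i,F]}(w^i_{u'}-w^i_u)\Big|\le C\big(\|\bw\|^2_{\pv;I'}+\|\phi\|_{1\text{-var};I'}\big).
\]
\end{enumerate}
By (R1) we can fix $\ep_0\in(0,1)$ such that, when $\mathsf s(I)\le\ep_0$, a solution passing through $0$ stays in $U_{1/4}$ on all of $I$.

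\begin{lemma}\label{lem:osc}
Let $s<t$ and $\delta=\|\bb\|_{\pv;[s,t]}+(t-s)^H$. Suppose that $X_s\in K$, and that either $\delta\le\ep_0r_*/2$ or $X_t\in K$. Then $\rho(X_s,X_t)\le C\delta$.
\end{lemma}

\begin{proof}
If $\delta\le\ep_0r_*/2$, use the chart at $X_s$ with $r=2\delta/\ep_0$. Then $\mathsf s([s,t])\le\ep_0$, so $X_t\in D(X_s,r)$. Otherwise the claim holds because $\rho$ is bounded on $K\times K$.
\end{proof}

\section{Density estimates}\label{sec:dens}

Fix a smooth nondecreasing function $\psi$ equal to $0$ on $(-\infty,1/4]$ and to $1$ on $[3/4,\infty)$. For $I=[s,t]$ set $\psi_I(u)=\psi((u-s)/(t-s))$. Cut $[1,2]$ into $2n$ consecutive equal intervals $I_1,\dots,I_{2n}$, and let $\mathcal G$ be the finite set of paths $\psi_{I_j}e_i$.

For $k\ge0$, let $\cd_k$ be the family of dyadic intervals $J=[t_J,t_J+2^{-k})\subset[0,\infty)$. For $J\in\cd_k$ put
\[
J^+=J+2^{-k},\quad J^{++}=J+2\cdot2^{-k},\quad\hat J=[t_J,t_J+3\cdot2^{-k}],\quad g_J(t)=r_k\,g\big(2^k(t-t_J)\big).
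\]
If $g\in\operatorname{span}\mathcal G$, then $g_J\in\cs_{J^+}$ and $\|g_J\|_H=\|g\|_H$. We measure the size of the noise near $J$ by
\[
\xi_J=r_k^{-1}\|\bb\|_{\pv;\hat J}+\sum_{g\in\mathcal G}|W(g_J)|.
\]
By self-similarity and stationarity of increments, all the $\xi_J$ have the same law. This law has Gaussian tails.

\subsection{Lower bounds}
The next proposition plays the role of the strong Markov property.

\begin{proposition}\label{prop:low}
Let $L\ge1$. There are $k_0,c,C$, depending on $L$, with the following property. Let $k\ge k_0$, $J\in\cd_k$ and $t\in J^{++}$. Let $E$ be an event and $\sigma$ a random time such that $\sigma\in J$ and $X_\sigma\in K$ on $E$. Assume that $\1_E$ and $\sigma\1_E$ are invariant under shifts in $\cs_{J^+}$. Then for every Borel function $f\ge0$,
\[
\EE[\1_Ef(X_t)]\ge c\,\EE\Big[\1_E\1_{\{\|\bb\|_{\pv;\hat J}\le Lr_k\}}\frac{e^{-C\xi_J}}{v(X_\sigma,r_k)}\int_{D(X_\sigma,2r_k)}f(y)\,dy\Big].
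\]
\end{proposition}

\begin{proof}
\textit{Step 1: The unit scale.} Fix $Y\in\mathcal Y$. The usual proof of the Chow--Rashevskii theorem \cite[Chapter 3]{ABB} provides indices $i_1,\dots,i_n\ge1$ and an arbitrarily small point $(t_1,\dots,t_n)$ at which the map $(s_1,\dots,s_n)\mapsto e^{s_nY_{i_n}}\circ\dots\circ e^{s_1Y_{i_1}}(0)$ has invertible differential. For small $\ep>0$ consider the controls
\[
g_z=\sum_{j=1}^n\big((t_j+\ep z_j)\psi_{I_j}-t_j\psi_{I_{2n+1-j}}\big)e_{i_j}\in\operatorname{span}\mathcal G,\qquad|z|\le1.
\]
Solve \eqref{eq:chart} from $0$ with $\phi=0$ and $w=g_z$. The trajectories stay in $U_{1/4}$, and the terminal point is a diffeomorphic function of $z\in\overline U_1$ which vanishes at $z=0$. By degree theory, every continuous map uniformly close to this one covers a fixed ball around $0$.

By (R2) and the compactness of $\mathcal Y$, we thus find $\ep_1>0$ and a finite set $\mathcal A$ of affine maps $z\mapsto g_z\in\operatorname{span}\mathcal G$ such that, for each $Y\in\mathcal Y$, some member of $\mathcal A$ has the following property. Let $\mathsf s([0,3])\le\ep_1$, $u_0\in[0,1]$ and $u_1\in[2,3]$. Then the solution driven by $(\phi,T_{g_z}\bw)$ with $y_{u_0}=0$ stays in $U_{1/2}$ on $[u_0,u_1]$, and $z\mapsto y_{u_1}$ is a $C$-Lipschitz map on $\overline U_1$ whose image contains $U_{\ep_1}$. Uniformity in $u_0,u_1$ follows by freezing $(\phi,\bw)$ outside $[u_0,u_1]$.

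\textit{Step 2: Rescaling.} Take $\omega\in E$ with $\|\bb\|_{\pv;\hat J}\le Lr_k$. Use the chart $\Phi$ at $x=X_\sigma$ with $r=\lambda r_k$, and map $\hat J$ affinely onto $[0,3]$. Then $\mathsf s([0,3])\le L/\lambda+3\lambda^{-1/H}$. Since the $Y_i$ are bounded, $\Phi(U_{\ep_1})\supset D(x,c\ep_1r)$. Fix $\lambda=\lambda(L)$ so large that $\mathsf s([0,3])\le\ep_1$ and $\Phi(U_{\ep_1})\supset D(x,2r_k)$. Then choose $k_0$ with $\lambda r_{k_0}\le r_*$.

The shift $h_z=\lambda(g_z)_J\in\cs_{J^+}$ acts in the chart as translation by $g_z$. Step 1 and the area formula give
\[
\sum_{\mathcal A}\int_{U_1}f\big(X_t(\omega+h_z)\big)\,dz\ge c\int_{U_{\ep_1}}f\circ\Phi\ge\frac{c}{v(x,r_k)}\int_{D(x,2r_k)}f.
\]
Moreover $\|h_z\|_H\le C$ and $|W(h_z)|\le C\xi_J$. So \eqref{eq:CM} and the invariance of $E$ give
\[
\EE[\1_Ef(X_t)]\ge c\,\EE\big[\1_Ee^{-C\xi_J}f(X_t(\omega+h_z))\big].
\]
Integrate this over $z\in U_1$ and sum over $\mathcal A$.
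\end{proof}

\begin{corollary}\label{cor:pos}
For every Borel function $f\ge0$ we have $\int_a^b\EE[f(X_t)]\,dt\ge c\int_Kf$.
\end{corollary}

\begin{proof}
Take $L=1$, $k\ge k_0$ and $J\in\cd_k$ with $\hat J\subset(a,b)$. Fix $y\in K$, and set $\sigma=t_J$ and $E=\{X_\sigma\in D(y,r_k)\}$.

By Chow's theorem, a smooth control steers the driftless system from $x_0$ to $e^{-\sigma V_0}(y)$. Run this control in a very short initial time and keep it constant afterwards. The resulting solution of \eqref{eq:sde} lies in $D(y,r_k)$ at time $\sigma$. By the support theorem, $E\cap\{\|\bb\|_{\pv;\hat J}<r_k\}$ therefore has positive probability.

Proposition \ref{prop:low} now gives $\EE[f(X_t)]\ge c_y\int_{D(y,r_k)}f$ for all $t\in J^{++}$, with $c_y>0$. Finitely many such balls cover $K$.
\end{proof}

\subsection{Upper bounds with a weight}
Set $\bar\gamma=\min(2\gamma,1)$ and fix $\theta\in(H,\bar\gamma)$. For a rough path $\bw$ on $[0,1]$ define
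\[
R(\bw)=1+\sup_{I}\frac{\|\bw\|_{\pv;I}}{|I|^\gamma}+\sup_{I,\,|e|=1}\frac{|I|^\theta}{\osc_I\langle e,w\rangle},
\]
where $I$ ranges over the subintervals of $[0,1]$.

\begin{lemma}\label{lem:R}
The variable $R(\bb)$ has moments of all orders. Moreover, there is $c_0>0$ such that if $M\ge2$, $h$ is $1/M$-Lipschitz and $R(T_h\bw)\ge M/2$, then $R(\bw)\ge c_0M$.
\end{lemma}

\begin{proof}
Let $\zeta_I=|I|^H/\inf_e\osc_I\langle e,B\rangle$. Its law does not depend on $I$. For fixed $e$ and $m$, the vector $(\langle e,B_{j/m}\rangle)_{1\le j\le m}$ has a bounded density, so $\PP(\osc_{[0,1]}\langle e,B\rangle\le3\ep)\le C_m\ep^m$. Using an $\ep^2$-net of the sphere we get
\[
\PP(\zeta_{[0,1]}\ge1/\ep)\le C_m\ep^{m-2d}+\PP\big(\sup\nolimits_{[0,1]}|B|>1/\ep\big).
\]
Thus $\zeta_I$ has all moments. The last term of $R(\bb)$ is at most $C\sup_J|J|^{\theta-H}\zeta_J$, over dyadic $J\subset[0,1]$. Its $m$-th moment is at most $C\sum_J|J|^{m(\theta-H)}$, which is finite for large $m$.

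For the second claim we may assume $R=R(\bw)\le M/2$. Then
\[
\osc_I\langle e,w+h\rangle\ge|I|^\theta/R-|I|/M\ge|I|^\theta/(2R).
\]
Together with \eqref{eq:transl} this gives $R(T_h\bw)\le CR$.
\end{proof}

\begin{proposition}\label{prop:up}
Let $I=[s,t]\subset[0,\infty)$ with $r:=|I|^H\le r_*$. There is a random variable $\crr_I\ge1$, with all moments bounded uniformly in $I$, such that:
\begin{enumerate}
\item[(a)] $\|\bb\|_{\pv;I}\le\crr_I\,r$.
\item[(b)] $\crr_I(\omega+h)\le3\crr_I(\omega)$ if $\|h\|_H\le1$ and $h$ is constant on $I$.
\item[(c)] Let $\Gamma,\Gamma^*\ge0$ be random variables with $\Gamma(\omega+h)\le\Gamma^*(\omega)$ for all $h\in\cs_I$ such that $\|h\|_H\le1$. Then for every Borel function $f\ge0$ vanishing off $K$,
\[
\EE[\Gamma f(X_t)]\le C\,\EE\Big[\Gamma^*\crr_I\int_{D(X_t,2r)}\frac{f(y)}{v(y,r)}\,dy\Big].
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $w_u=r^{-1}(B_{s+u|I|}-B_s)$ for $u\in[0,1]$, and write $R=R(\bw)$. Let $M\in\{2,4,8,\dots\}$. The integers $N,N_1,N_2,\dots$ below do not depend on $M$, $I$ or $\omega$. Since $M\ge2$, constants can be absorbed into powers of $M$.

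\textit{Step 1: Non-degeneracy.} Suppose that $R\le M$ and $X_t\in K$. Use the chart $\Phi_{X_t,r}$, in which $\phi(u)=u$ and $y_1=0$. On $I^*=[1-\delta,1]$, with $\delta=(\ep_0/2M)^p$, we have $\mathsf s(I^*)\le\ep_0$. So $y$ stays in $U_{1/4}$ there.

Fix a unit vector $e\in\R^n$ and put $\|F\|_e=\sup_{u\in I^*}|\langle e,Z_u^F\rangle|$. For $u\in I^*$ and $0<\ell\le\delta$, choose an interval of length $\ell$ in $I^*$ containing $u$. On it, apply the lower bound on oscillations given by $R\le M$, in the direction of the vector $(\langle e,Z_u^{[Y_i,F]}\rangle)_{i\le d}$. By (R3) we obtain
\[
M^{-1}\ell^\theta\,\|[Y_i,F]\|_e\le C\big(\|F\|_e+M^2\ell^{\bar\gamma}\big),\qquad1\le i\le d.
\]
Recall that $\bar\gamma>\theta$, and take for $\ell$ a large negative power of $M$. We see that $\|[Y_i,F]\|_e\ge M^{-N_1}$ implies $\|F\|_e\ge M^{-N_2}$, with $N_2$ depending on $N_1$.

Since $Z_1^F=F(0)$, we have $\|Y_{[\alpha]}\|_e\ge c$ for some $|\alpha|\le l$. After at most $l-1$ iterations we get $\max_{1\le i\le d}\|Y_i\|_e\ge M^{-N_3}$, for every unit vector $e$.

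\textit{Step 2: A finite family of shifts.} Cut $I^*$ into $M^{N_4}$ equal intervals $I^*_j$. By (R1), the increments of $Z^{Y_i}$ are $O(M|u-u'|^\gamma)$. So for $N_4$ large, the bounded vectors $\int Z_u^{Y_i}\,d\psi_{I_j^*}(u)$ include, for each $e$, one whose component along $e$ is at least $\frac12M^{-N_3}$ in absolute value. We can therefore select $n$ of them successively, each at distance at least $\frac12M^{-N_3}$ from the span of the previous ones. They form a matrix whose inverse has norm bounded by a power of $M$.

Let $\tilde h_1,\dots,\tilde h_n$ be the corresponding paths $\psi_{I^*_j}e_i$, each of total variation $1$. Define $h_z\in\cs_I$ by
\[
h_z(s+u|I|)=r\,M^{-N_5}\sum_{j=1}^nz_j\tilde h_j(u).
\]
Let $\mathcal F_M$ be the deterministic family of the maps $z\mapsto h_z$ obtained from all possible selections. For $N_5$ large and $|z|\le2$, each of them satisfies $\|h_z\|_H\le1$ and translates $w$ by a $1/M$-Lipschitz path.

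Now use the $C^2$ bound in (R2) and Proposition \ref{prop:nsw}. For $N_5$ and then $N$ large, we have $|\mathcal F_M|\le M^N$, and the member selected above satisfies
\begin{equation}\label{eq:inj}
\begin{gathered}
z\mapsto X_t(\omega+h_z)\ \text{ is injective on }\overline U_2,\text{ with values in }D(X_t(\omega),r)\\
\text{and Jacobian at least }M^{-N}v(X_t(\omega),r)\text{ in absolute value.}
\end{gathered}
\end{equation}

\textit{Step 3: Averaging.} For $h_\cdot\in\mathcal F_M$, let $E=E_{M,h_\cdot}$ be the event that $M/2\le R<M$, $X_t\in K$ and \eqref{eq:inj} holds. These events cover $\{X_t\in K\}$ up to a null set. Put $\Theta(h_\cdot)=\sup_{|z|\le1}e^{|W(h_z)|}$, whose moments are uniformly bounded. Averaging \eqref{eq:CM} over $z\in U_1$ gives
\[
\EE[\1_E\Gamma f(X_t)]\le C\,\EE\Big[\Gamma^*\Theta(h_\cdot)\int_{U_1}\1_E(\omega+h_z)f\big(X_t(\omega+h_z)\big)\,dz\Big].
\]
Suppose the inner integral is nonzero, and pick $z_0\in U_1$ with $\omega+h_{z_0}\in E$. Lemma \ref{lem:R} gives $R(\omega)\ge c_0M$. Apply \eqref{eq:inj} at $\omega+h_{z_0}$, and put $x'=X_t(\omega+h_{z_0})$. Then $z\mapsto X_t(\omega+h_z)$ is injective on $U_1$, has Jacobian at least $M^{-N}v(x',r)$, and takes values in $D(x',r)\subset D(X_t(\omega),2r)$. So the inner integral is at most
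\[
CM^N\1_{\{R\ge c_0M\}}\int_{D(X_t,2r)}\frac{f(y)}{v(y,r)}\,dy.
\]
Summing over all the events proves (c) with
\[
\crr_I=R+\sum_M\sum_{h_\cdot\in\mathcal F_M}M^N\1_{\{R\ge c_0M\}}\Theta(h_\cdot).
\]
The moments of $\crr_I$ are bounded by Lemma \ref{lem:R} and the Cauchy--Schwarz inequality, and (a) is clear. A shift as in (b) leaves $R$ unchanged and changes $W(h_z)$ by at most $1$, which proves (b).
\end{proof}

Set $\delta_0=\min(a,r_*^{1/H})$. For $t\ge a$, apply (c) with $I=[t-\delta_0,t]$. For $f,\Gamma,\Gamma^*$ as in (c) this gives
\begin{equation}\label{eq:one}
\EE[\Gamma f(X_t)]\le C\,\|\Gamma^*\|_{L^2}\int f .
\end{equation}

\subsection{Bivariate bound}

\begin{proposition}\label{prop:two}
For every Borel function $f\ge0$ vanishing off $K$,
\[
\EE\Big[\Big(\int_a^bf(X_t)\,dt\Big)^2\Big]\le C\iint f(x)f(y)\,G(x,y)\,dx\,dy.
\]
\end{proposition}

\begin{proof}
Let $a\le s<t\le b$. Put $u=\min(t-s,\delta_0)$, $r=u^H$ and $I=[t-u,t]$. Apply Proposition \ref{prop:up}(c) with $\Gamma=\Gamma^*=f(X_s)$.

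If $X_s\in K$ and $y\in K\cap D(X_t,2r)$, then $\rho(X_s,y)\le C\crr_Ir$. This is trivial when $u=\delta_0$, and otherwise follows from (a) and Lemma \ref{lem:osc}. Hence
\[
\EE[f(X_s)f(X_t)]\le C\,\EE\big[\crr_I^{\bar Q+1}\tilde f(X_s)\big],\qquad
\tilde f(x)=f(x)\int\frac{f(y)\,dy}{(1+\rho(x,y)/r)^{\bar Q}\,v(y,r)}.
\]
Shifts in $\cs_{[s-\delta_0,s]}$ are constant on $I$. So (b) and \eqref{eq:one} bound the right-hand side by $C\int\tilde f$.

Write $\rho=\rho(x,y)\wedge1$. By \eqref{eq:doub}, the denominator in $\tilde f$ is at least $c\,v(y,r\vee\rho)$. The integral of its reciprocal over $(s,t)$ is therefore at most
\[
C\Big(1+\frac{\rho^{1/H}}{v(y,\rho)}+\int_\rho^1\frac{r^{1/H}}{v(y,r)}\frac{dr}{r}\Big)\le C\,G(x,y).\qedhere
\]
\end{proof}

\section{Concentration across scales}\label{sec:conc}

Let $S$ be a finite nonempty set of nonnegative integers. Choose $J_k\in\cd_k$ for each $k\in S$, and put
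\begin{equation}\label{eq:Xi}
\Xi=\Big(\sum_{k\in S}\xi_{J_k}^2\Big)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:conc}
With constants independent of $S$ and of the $J_k$, for all $h\in\ch$ and $\lambda\ge0$,
\[
\Xi(\omega+h)\le C\big(\Xi(\omega)+\|h\|_H\big),\qquad\PP\big(\Xi>C_1(|S|^{1/2}+\lambda)\big)\le e^{-\lambda^2/2}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:transl} we have $\xi_{J_k}(\omega+h)\le C(\xi_{J_k}(\omega)+b_k(h))$, where
\[
b_k(h)=r_k^{-1}\|h\|_{\qv;\hat J_k}+\sum_{g\in\mathcal G}|\langle g_{J_k},h\rangle_\ch|.
\]
Write $h=\sum_{j\in\mathbb Z}h^j$, where $h^j$ carries the frequencies of modulus in $[2^j,2^{j+1})$. Put $a_j=\|h^j\|_H$, so that $\sum a_j^2=\|h\|_H^2$. For a small fixed $\ep>0$,
\[
\|h^j\|_{H\pm\ep}\le C2^{\pm\ep j}a_j,\qquad\|g_{J_k}\|_{H\mp\ep}\le C2^{\mp\ep k}.
\]
Use \eqref{eq:emb} with $H'=H\pm\ep$, together with $|\langle g,h\rangle_\ch|\le\|g\|_{H\mp\ep}\|h\|_{H\pm\ep}$. For both signs we get $b_k(h^j)\le C2^{\pm\ep(j-k)}a_j$. Hence
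\[
b_k(h)\le C\sum_j2^{-\ep|j-k|}a_j,
\]
and Young's convolution inequality gives $\sum_kb_k(h)^2\le C\|h\|_H^2$. This proves the first claim. The second follows from \eqref{eq:borell}, because $\EE[\Xi^2]=C|S|$.
\end{proof}

This gain survives when we also require $X$ to visit a small ball.

\begin{proposition}\label{prop:first}
There are constants $L_0,C$ with the following property. Let $y\in K$, let $J\in\cd_k$ meet $[a,b]$, and let $\varnothing\ne S\subset\{0,\dots,k\}$. Define $\Xi$ by \eqref{eq:Xi}, using the dyadic intervals which contain $J$. Then for $\lambda\ge0$,
\[
\PP\Big(X(J)\cap D(y,r_k)\ne\varnothing,\ \ \Xi\ge L_0(|S|^{1/2}+\lambda)\Big)\le C\,v(y,r_k)\,e^{-\lambda^2/8}.
\]
\end{proposition}

\begin{proof}
Let $E=\{\Xi\ge L_0(|S|^{1/2}+\lambda)\}$ and $E^*=\{\Xi>C_1(|S|^{1/2}+\lambda)\}$. By Lemma \ref{lem:conc} we can fix $L_0$ so that $\omega+h\in E$ and $\|h\|_H\le1$ imply $\omega\in E^*$.

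Put $c'=\ep_0r_*/2$. By the Cauchy--Schwarz inequality, the tail bound for $\xi_J$ and \eqref{eq:doub},
\[
\PP\big(E\cap\{(1+\xi_J)r_k>c'\}\big)\le Ce^{-\lambda^2/4}r_k^{\bar Q}\le Ce^{-\lambda^2/4}v(y,r_k).
\]

Now suppose that $(1+\xi_J)r_k\le c'$, that $2^i\le1+\xi_J<2^{i+1}$ for some $i\ge0$, and that $X(J)$ meets $D(y,r_k)$. Let $t\ge a$ be the right endpoint of $J$. By Lemma \ref{lem:osc}, $X_t\in D(y,C2^ir_k)$, a ball of bounded radius. Apply \eqref{eq:one} to the indicator of this ball, with
\[
\Gamma=\1_E\1_{\{1+\xi_J\ge2^i\}},\qquad\Gamma^*=\1_{E^*}\1_{\{C(1+\xi_J)\ge2^i\}}.
\]
The contribution of the index $i$ is at most
\[
C2^{i\bar Q}\,v(y,r_k)\,e^{-\lambda^2/8}\,\PP\big(C(1+\xi_J)\ge2^i\big)^{1/4}.
\]
Summing over $i$ finishes the proof.
\end{proof}

\section{Hitting probabilities and capacities}\label{sec:hit}

It suffices to prove \eqref{eq:main} for nonempty compact $A$. Indeed, the hitting probability of a Borel set is the supremum over its compact subsets by Choquet's capacitability theorem, and the same is true of $\capa$ by definition. The statement on polar sets then follows by taking countable unions.

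For a finite measure $\mu$ on $A$, of total mass $|\mu|$, we define
\[
f_m^\mu(x)=\int\frac{\1_{D(z,r_m)}(x)}{v(z,r_m)}\,\mu(dz),\qquad\text{so that}\quad\int f_m^\mu=|\mu|.
\]

\subsection{Lower bound on hitting probabilities}
Let $z,z'\in A$. Average the $k$-th term of $G_\infty(x,y)$ over $x\in D(z,r_m)$ and $y\in D(z',r_m)$. For $k\le m$ the result is at most $C\kappa_k(z')\1_{\{\rho(z,z')<3r_k\}}$. For $k>m$, integrating first in $x$ gives at most $C2^{m-k}\kappa_m(z')\1_{\{\rho(z,z')<3r_m\}}$. By \eqref{eq:kern}, the average of $G$ is thus at most $CG(z,z')$.

Let $\mu$ be a probability measure on $A$ of finite energy, and put $\mathcal Z_m=\int_a^bf_m^\mu(X_t)\,dt$. Corollary \ref{cor:pos} gives $\EE[\mathcal Z_m]\ge c$. Proposition \ref{prop:two} and the preceding computation give $\EE[\mathcal Z_m^2]\le C\mathcal E(\mu)$. Hence
\[
\PP\big(\rho(X([a,b]),A)\le r_m\big)\ge\PP(\mathcal Z_m>0)\ge\frac{\EE[\mathcal Z_m]^2}{\EE[\mathcal Z_m^2]}\ge\frac{c}{\mathcal E(\mu)}.
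\]
Letting $m\to\infty$ and optimizing over $\mu$ proves the lower bound in \eqref{eq:main}.

\subsection{Upper bound on hitting probabilities}
Let $\tau=\inf\{t\ge a:X_t\in A\}$. On $\{\tau\le b\}$, let $J_k$ be the interval of $\cd_k$ containing $\tau$, and write $\xi_k=\xi_{J_k}$. No constant below depends on the truncation level $m$.

\smallskip\noindent\textit{Step 1: Equilibrium measures.} The kernels
\[
\tilde G_m(x,y)=1+\sum_{k=0}^m\Big(\frac{2^{-k}}{\Lambda(x,r_k)}+\frac{2^{-k}}{\Lambda(y,r_k)}\Big)\Big(1-\frac{\rho(x,y)}{r_k}\Big)_+
\]
are continuous and symmetric, increase with $m$, and satisfy $\tilde G_m\asymp G_m$ on $K\times K$. Let $\mu_m$ minimize the $\tilde G_m$-energy among probability measures on $A$, and let $\mathcal I_m$ be the minimum. By monotone convergence, any weak limit point $\mu$ of $(\mu_m)$ satisfies $\mathcal E(\mu)\le C\lim\mathcal I_m$. Thus $\lim1/\mathcal I_m\le C\capa(A)$. Setting $\nu=\mu_m/\mathcal I_m$, it is enough to prove that
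\begin{equation}\label{eq:goal}
\PP(\tau\le b)\le C|\nu|.
\end{equation}

Compare $\mu_m$ with $(1-\ep)\mu_m+\ep\delta_x$. This shows that $\int\tilde G_m(x,z)\nu(dz)\ge1$ for all $x\in A$. The $\mu_m$-average of this continuous function is $1$, so equality holds on the support of $\nu$. Put
\[
\pi_k(x,\lambda)=\int_{D(x,\lambda r_k)}\kappa_k\,d\nu .
\]
We claim that there are constants $c_1,C_2$ such that for all $x\in A$,
\begin{equation}\label{eq:pot}
|\nu|+\sum_{k\le m}\pi_k(x,1)\ge3c_1,\qquad\sum_{k\le m}\pi_k(x,4)\le C_2.
\end{equation}
The first inequality is immediate. For the second, let $x'$ be a point of the support of $\nu$ nearest to $x$. Then $\rho(x',z)\le2\rho(x,z)$ for all $z$ in the support. Hence $\pi_k(x,4)\le\pi_k(x',8)$, and the claim follows from \eqref{eq:kern} and the equality at $x'$.

Let $\mathcal N_k$ be a maximal $r_k$-separated subset of $A$. By \eqref{eq:doub}, the balls $D(y,2r_k)$ with $y\in\mathcal N_k$ have bounded overlap. We also have $2^kv(y,r_k)\pi_k(y,2)\le C\nu(D(y,2r_k))$, and $\pi_k(y,2)\le\pi_k(z,4)$ for $z\in D(y,2r_k)$. Therefore
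\begin{equation}\label{eq:energy}
\sum_{k\le m}\sum_{y\in\mathcal N_k}2^kv(y,r_k)\,\pi_k(y,2)^2\le C\int\sum_{k\le m}\pi_k(z,4)\,\nu(dz)\le C|\nu|.
\end{equation}

\smallskip\noindent\textit{Step 2: Bad scales.} With $L_0$ as in Proposition \ref{prop:first}, define
\[
E_{\rm bad}=\Big\{\tau\le b,\ \ \sum_{k\le m}\pi_k(X_\tau,1)\,\xi_k^2\ge10\,C_2L_0^2\Big\}.
\]
We show that $\PP(E_{\rm bad})\le C|\nu|$. For $j\ge1$ put $\epsilon_j=C_22^{-j}$. Every $u\in[0,C_2]$ satisfies
\[
u\le\sum_{j\ge1}\epsilon_j\1_{\{u>\epsilon_j\}}\le2u.
\]
Work on $E_{\rm bad}$ and write $x=X_\tau$. Let
\[
T_j=\{k\le m:\pi_k(x,1)>\epsilon_j\},\qquad T_j'=\{k\le m:\pi_k(x,3)>\epsilon_j\}.
\]
By the definition of $E_{\rm bad}$ and by \eqref{eq:pot},
\[
\sum_j\epsilon_j\sum_{k\in T_j}\xi_k^2\ge10\,C_2L_0^2,\qquad\sum_j\epsilon_j\big(|T_j'|+2^{j/2}\big)\le5C_2.
\]
So for some $j$,
\begin{equation}\label{eq:pigeon}
\sum_{k\in T_j}\xi_k^2\ge2L_0^2\big(|T_j'|+2^{j/2}\big)\ge L_0^2\big(|T_j'|^{1/2}+2^{j/4}\big)^2.
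\end{equation}
In particular $T_j\ne\varnothing$. Let $k=\max T_j$, and choose $y\in\mathcal N_k$ with $\rho(x,y)<r_k$. The set
\[
S(j,k,y)=\{i\le k:\pi_i(y,2)>\epsilon_j\}
\]
is a deterministic function of $(j,k,y)$. For $i\le k$ we have $\pi_i(x,1)\le\pi_i(y,2)\le\pi_i(x,3)$, so that
\[
T_j\subset S(j,k,y)\subset T_j'.
\]
Thus $\pi_k(y,2)>\epsilon_j$. Moreover, by \eqref{eq:pigeon}, the event of Proposition \ref{prop:first} occurs with $J=J_k$, $S=S(j,k,y)$ and $\lambda=2^{j/4}$.

At most $C2^k$ intervals of $\cd_k$ meet $[a,b]$. A union bound over $j,k,y,J$, followed by \eqref{eq:energy}, gives
\begin{align*}
\PP(E_{\rm bad})&\le C\sum_{j\ge1}e^{-2^{j/2}/8}\sum_{k\le m}\sum_{y\in\mathcal N_k}2^kv(y,r_k)\1_{\{\pi_k(y,2)>\epsilon_j\}}\\
&\le C\sum_{j\ge1}4^je^{-2^{j/2}/8}\,|\nu|\le C|\nu|.
\end{align*}

\smallskip\noindent\textit{Step 3: Good scales.} Fix $L\ge1$ with $c_1L^2\ge10\,C_2L_0^2$, and let $k_0$ be given by Proposition \ref{prop:low}. Put $f=f_m^\nu$. For $k\le m$ and $x\in A$ we have $\int_{D(x,2r_k)}f\ge\nu(D(x,r_k))$, whence
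\[
\frac{2^{-k}}{v(x,r_k)}\int_{D(x,2r_k)}f\ge c\,\pi_k(x,1).
\]
Let $k_0\le k\le m$ and $J\in\cd_k$. The event $E=\{\tau\le b,\ \tau\in J\}$, and the value of $\tau$ on it, are determined by $X$ up to the right endpoint of $J$. They are therefore invariant under $\cs_{J^+}$. Apply Proposition \ref{prop:low} with $\sigma=\tau$, integrate over $t\in J^{++}$, and sum over $J$. This yields
\[
\EE\big[\1_{\{\tau\le b\}}\1_{\{\xi_k\le L\}}\pi_k(X_\tau,1)\big]\le C\,\EE\Big[\1_{\{\tau\le b\}}\int_{J_k^{++}}f(X_t)\,dt\Big].
\]
If $t\in J_k^{++}$, then $2^{-k}<t-\tau<3\cdot2^{-k}$. So each $t$ lies in at most two of these intervals, all of which are contained in $[a,b+3]$. Summing over $k$ and using \eqref{eq:one} with $\Gamma=1$, we obtain
\begin{equation}\label{eq:good}
\EE\Big[\1_{\{\tau\le b\}}\sum_{k=k_0}^m\1_{\{\xi_k\le L\}}\pi_k(X_\tau,1)\Big]\le C\int_a^{b+3}\EE[f(X_t)]\,dt\le C|\nu|.
\end{equation}

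\smallskip\noindent\textit{Step 4: Conclusion.} On $A$ we have $|\nu|+\sum_{k<k_0}\pi_k(\cdot,1)\le C_3|\nu|$. If $C_3|\nu|>c_1$, then \eqref{eq:goal} is trivial. Otherwise \eqref{eq:pot} gives $\sum_{k=k_0}^m\pi_k(\cdot,1)\ge2c_1$ on $A$.

Hence on $\{\tau\le b\}$ one of two things happens. Either the scales with $\xi_k\le L$ contribute at least $c_1$ to $\sum_{k=k_0}^m\pi_k(X_\tau,1)$, or the scales with $\xi_k>L$ do. The first case has probability at most $C|\nu|$, by \eqref{eq:good} and Markov's inequality. In the second case $E_{\rm bad}$ occurs, by the choice of $L$. This proves \eqref{eq:goal}, and with it Theorem \ref{thm:main}. \qed

\subsection{Explicit capacities}

\begin{proof}[Proof of Corollary \ref{cor}]
The lowest power of $r$ occurring in $\Lambda(y,r)$ is $r^{Q(y)}$. So $G(y,y)<\infty$ if and only if $Q(y)<1/H$. Since $\capa(\{y\})=1/G(y,y)$, this proves (iii).

If $Q$ is constant, the coefficient of $r^Q$ in $\Lambda(y,r)$ is continuous and positive. Then $v(y,r)\asymp r^Q$ uniformly on $K$, and $G\asymp{\rm K}_{Q-1/H}(\rho)$ on $K\times K$, which is (ii). In the elliptic case $Q=n$ and $\rho(x,y)\asymp|x-y|$ on $K\times K$, which gives (i).
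\end{proof}

\begin{remark}\label{rem:fbm}
For $X=x_0+B$ the proof covers all $H\in(0,1)$, because no lift is needed. Take $p>1/H$ and $q$ with $\max(H,1/2)<1/q<\min(1,H+1/2)$. Replace $\bb$ by $B$, so that \eqref{eq:transl} is the triangle inequality. Use the charts $\Phi(y)=x+ry$ without cutoff, so that \eqref{eq:chart} reads $dy=dw$. Then (R1) and (R2) are trivial and $Z^{Y_i}\equiv e_i$. Thus (R3), the last term of $R$, and the iteration in Step 1 of Proposition \ref{prop:up} can be dropped. The rest of the argument is unchanged.
\end{remark}

\subsection{Drifts of higher order}

\begin{proof}[Proof of Proposition \ref{prop:ex}]
On bounded parts of the line $\{x_1=0\}$ we have $v(x,r)\asymp r^{\ell+1}$ and $\rho(x,y)\asymp|x_2-y_2|^{1/\ell}$. So on this line
\[
G(x,y)\asymp|x_2-y_2|^{-\beta_0},\qquad\beta_0=\frac{\ell+1-1/H}{\ell}.
\]
The condition $\ell>1/H$ is equivalent to $\beta_0>H$. Fix $\beta_1\in(H,\beta_0)$. By the energy method, $\capa(\{0\}\times F)=0$ for every compact set $F$ of Hausdorff dimension at most $\beta_1$.

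Let $\tilde X$ solve the equation without drift. Then $X_t=\tilde X_t+(0,t)$ and $\tilde X^1=B^1$. Choose $\gamma>1/\ell$ and apply Lemma \ref{lem:osc} to $\tilde X$. For zeros $s,t\in[1,2]$ of $B^1$ this gives
\[
|\tilde X_t^2-\tilde X_s^2|\le C(\omega)|t-s|^{\gamma\ell}.
\]
Since $\gamma\ell>1$, the map $t\mapsto X_t^2$ is locally bi-Lipschitz on the set of these zeros. That set has dimension $1-H$ with positive probability \cite[Chapter 18]{Ka}. Hence there is a unit interval $I$ such that the compact set
\[
\Sigma=I\cap\{X_t^2:t\in[1,2],\ B_t^1=0\}
\]
has dimension at least $1-H>1-\beta_1$ with positive probability.

Let $F\subset I$ be an independent fractal percolation set with retention probability $2^{\beta_1-1}$. Almost surely $\dim F\le\beta_1$. By Hawkes' theorem \cite[Chapter 9]{MP}, $F$ meets any given compact subset of $I$ of dimension greater than $1-\beta_1$ with positive probability. By Fubini's theorem, some realization of $F$ satisfies both $\dim F\le\beta_1$ and $\PP(\Sigma\cap F\ne\varnothing)>0$. The set $A=\{0\}\times F$ has the required properties.
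\end{proof}

\end{document}
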